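# A breakdown criterion for Einstein vacuum equations in terms of the lapse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an asymptotically flat vacuum space-time with a maximal foliation whose lapse and volume radius are bounded from below. We prove that it can be continued as long as the flux of the gradient of the lapse through spheres of radius $r$ is $O(r^{2+\alpha})$, for some $\alpha>0$ and with a constant integrable in time. The second fundamental form and the curvature are not assumed to be bounded. The condition corresponds to a $C^{1/2+}$ metric, half a derivative below the criteria of Klainerman–Rodnianski, Parlongue and Wang. In particular $k\in L^2_tL^p_x$ with $p>6$ is sufficient.

## 1. Breakdown for Einstein equations

### 1.1 Introduction

Let $\mathbf g=-n^2dt^2+g_{ij}dy^idy^j$ solve $\mathbf{Ric}(\mathbf g)=0$ on $[0,t_*)\times\mathbb R^3$, with maximal leaves $\Sigma_t$. The metric $g$, the second fundamental form $k$ and the lapse $n$ satisfy
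$$\partial_tg=-2nk,\qquad \partial_tk=-\nabla^2n+n(Ric-2k\cdot k),\tag{1.1}$$
$$\operatorname{tr}k=0,\quad \operatorname{div}k=0,\quad R=|k|^2,\quad \Delta n=|k|^2n,\quad n\to1\text{ at infinity}.\tag{1.2}$$
In particular $0<n\le1$.

We call the solution *regular* if the leaves are asymptotically flat as in [CK] and if, on each compact time interval, $g$ is uniformly equivalent to the Euclidean metric and $k,\partial g,\partial n\in C_tH^m$ for all $m$. The known continuation result in this setting is the following.

**Theorem 1.1.1** ([KR], [P]). *A regular solution extends, with its maximal foliation, beyond $t_*<\infty$ if $n^{-1}$ is bounded and*
$$\int_0^{t_*}\big(\|k\|_{L^\infty}+\|\nabla\log n\|_{L^\infty}\big)^2dt<\infty .$$

For $0<\alpha\le1$ we set
$$\mathfrak m_\alpha(t)=\sup_B\,|B|^{-\frac{2+\alpha}3}\int_B\Delta n ,$$
where $B$ runs over the geodesic balls of $\Sigma_t$ of radius at most $1$. The integral is the flux of $\nabla n$ through $\partial B$, that is, $4\pi$ times the Komar mass of $B$.

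**Theorem 1.1.2 [Main theorem].** *Consider a regular solution on $[0,t_*)$, $t_*<\infty$. Suppose that:*

*a) $n\ge\Delta_1^{-1}$;*

*b) every geodesic ball of radius $r\le1$ in every leaf has volume at least $\Delta_1^{-1}r^3$;*

*c) $\int_0^{t_*}\mathfrak m_\alpha(t)\,dt\le\Delta_2$ for some $\alpha>0$.*

*Then $k$, $\nabla\log n$ and the curvature remain bounded, with all their spatial derivatives, and the solution extends with its maximal foliation beyond $t_*$.*

Hölder's inequality gives $\mathfrak m_{1-6/p}\le\|k\|_{L^p}^2$, whence:

**Corollary 1.1.3 [Breakdown criterion].** *If a) and b) hold up to a finite breakdown time $t_*$, then*
$$\int_0^{t_*}\mathfrak m_\alpha\,dt=\infty\ \text{ for all }\alpha>0,\qquad \int_0^{t_*}\|k\|^2_{L^p(\Sigma_t)}dt=\infty\ \text{ for all }p>6 .$$

### 1.2 Remarks on the theorems

For a bounded subharmonic function on Euclidean space and $\alpha<1$, finiteness of $\mathfrak m_\alpha$ is equivalent to $C^{1,\alpha}$ regularity. So c) is a Hölder condition on $\nabla n$. It gives for $k$ only a Morrey bound, under which $k$ may have size $r^{-1/2+\alpha/2}$ on a ball of radius $r$.

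Hypothesis a) is that of [P], and b) is the volume radius hypothesis of [KRS]. If $k\in L^2_tL^\infty_x$, then b) and c) hold. For regular solutions the main theorem therefore contains Theorem 1.1.1 and removes its assumption on $\nabla\log n$, a question discussed in [P, §1.2].

Anderson's criterion [A2] requires bounded curvature. Wang [W] lowered the time exponent of Theorem 1.1.1 to $1$, in CMC gauge. The bounded $L^2$ curvature theorem [KRS] gives continuation under b) and $L^2$ bounds for $Ric$ and $\nabla k$. In all these results the hypothesis bounds the Bel–Robinson energy, directly or by Gronwall's lemma. Under c) that argument is not available.

We do not reach the endpoint $\alpha=0$, and we do not remove b). The criteria of [W] and [KRS] are therefore not special cases of ours.

The closest result in spirit is due to Ai, Ifrim and Tataru [AIT], who continue time-like minimal surfaces as long as the metric lies in $L^2_tB^{1/2}_{\infty,2}$. We take from them the aim of a *balanced* energy estimate, in which a Lipschitz norm is replaced by the square of a $C^{1/2}$ norm. For the Einstein equations the required normal form [Sh] is singular on parallel waves, and this is the main difficulty. We handle it by Young integration [Yo] in the interaction picture, a device used for semilinear equations in [CG].

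The other borrowed ingredients are the following. The gauge is a variant of that of [AM]. The lower bound on the harmonic radius follows the blow-up scheme of [A1]. The cancellation we use is the familiar vanishing of the three-graviton interaction for parallel momenta.

Section 1 reduces the main theorem to one estimate, Theorem 1.5.1, which is proved in Section 2.

### 1.3 Basic geometric control

Hypothesis c) will only be used on balls of bounded volume, so we may assume $\alpha\le1/4$. We fix
$$\delta=\alpha/4,\qquad \epsilon=\delta/4,\qquad \beta=\tfrac12+\epsilon .$$
Magnifying the space-time preserves the hypotheses, and makes $\Delta_2$ tend to $0$ as the factor tends to infinity.

#### 1.3.1 The gauge

Let $\partial_0$ be $n$ times the future unit normal. Let $L\ge1$, and let $\mathsf y$ be an $\mathbb R^3$-valued function with $\partial_0\mathsf y=0$. On each leaf we solve $\Delta x=L^2(x-\mathsf y)$ with $x-\mathsf y$ bounded, and put $V=\Delta x$, $b=\partial_0x$. Differentiating in time gives
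$$(\Delta-L^2)b^i=-2\operatorname{div}(nk\nabla x^i)=-2k(\nabla n,\nabla x^i)-2n\langle k,\nabla^2x^i\rangle,\qquad\partial_0V=L^2b.\tag{1.3}$$

Where $x$ is a chart, $\partial_0=\partial_t+b\cdot\partial$, $\Delta=g^{lm}\partial_l\partial_m+V\cdot\partial$ and $|\nabla^2x|\sim|\partial g|$. The evolution equations become
$$\partial_0g_{ij}=-2nk_{ij}-2g_{l(i}\partial_{j)}b^l,\tag{1.4}$$
$$\partial_0k_{ij}=-\tfrac n2g^{lm}\partial_l\partial_mg_{ij}-\partial_i\partial_jn+n\mathcal Q_{ij}+\Gamma^l_{ij}\partial_ln-2k_{l(i}\partial_{j)}b^l-ng_{l(i}\partial_{j)}V^l.\tag{1.5}$$
Here $\mathcal Q$ is a sum of contractions, by $g^{-1}$, of $\partial g\otimes\partial g$ and $k\otimes k$. With $\ell=\log\sqrt{\det g}$ and contractions taken with $g$, the definition of $V$ and the constraint $R=|k|^2$ read
$$\partial_lg_{il}=\partial_i\ell-V_i,\qquad-\Delta\ell=|k|^2+\tfrac14|\partial g|^2-\tfrac12\partial_lg_{im}\partial_mg_{il}+\partial_lV^l.\tag{1.6}$$
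We write $\gamma=(g,n,b)$, $u=(k,\partial\gamma)$ and $e=|k|^2+|\partial g|^2$.

A harmonic chart onto $B_r$ is *admissible* if $\frac12\le g\le2$ and $r^\delta[g]_{C^\delta}\le1$. Let $\rho(t)$ be the supremum of the $r$ such that every point of $\Sigma_t$ is the centre of an admissible chart onto $B_r$. When $\rho>1$ we use the following standard estimates for bounded functions $f$, in admissible charts.

- If $\Delta f$ is bounded, then $f\in W^{2,p}$ for all $p<\infty$.
- If $\int_{B_r}|\Delta f|\le Mr^{1+\tau}$ on all small balls, with $\tau\in(0,1)\cup(1,1+\delta]$, then $\|f\|_{C^\tau}\lesssim M+\|f\|_\infty$. The same hypothesis on $(\Delta-L^2)f$ gives $\|f\|_{C^\tau}\lesssim M$.
- (Caccioppoli) With the oscillation taken on $B_{2r}$, $\ \int_{B_r}|\nabla f|^2\lesssim \operatorname{osc}f\int_{B_{2r}}|\Delta f|+r(\operatorname{osc}f)^2$.

#### 1.3.2 Local energy estimates

Let $\bar g$ be a constant metric with $|g-\bar g|$ small on $B_{2r}$, and let $\bar\Delta$ and $\bar\ell$ be the associated quantities. Let $\chi$ be a cut-off for $B_r$ in $B_{2r}$, and put
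$$\mathcal J=-\int(\ell-\bar\ell)\,\bar\Delta\chi^2,\qquad\mathcal R=\int_{B_{2r}}\big(r^{-2}|g-\bar g|^2+r^{-1}|V|+|V|^2\big).$$

**Lemma 1.3.1.** *We have $C^{-1}\int\chi^2e-C\mathcal R\le\mathcal J\le C\int\chi^2e+C\mathcal R$. If $b$ is bounded, then*
$$r\,|\partial_t\mathcal J|\lesssim\int_{B_{2r}}|u|^2+\mathcal R+L^2r^3 .$$

**Proof.** Test the second equation of (1.6) with $\chi^2(\ell-\bar\ell)$. This bounds $\int\chi^2|\partial\ell|^2$ by a small multiple of $\int\chi^2e$ plus $C\mathcal R$.

Next test it with $\chi^2$ and freeze the coefficients. Two integrations by parts turn $\partial_lg_{im}\partial_mg_{il}$ into $|\partial_lg_{il}|^2=|\partial\ell-V|^2$, up to errors of the same kind. This proves the first claim.

For the second, use $\partial_t\ell=-b\cdot\partial\ell-\partial_lb^l$. Replacing $b$ by its mean in the first term changes $\partial_t\mathcal J$ by $O(r^{-1}\int|u|^2)$, by Poincaré's inequality. What remains are integrals of $\ell$ and $b$ against $\bar\Delta\partial\chi^2$. These are estimated by testing (1.6) and (1.3) with $\partial\chi^2$. ∎

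In particular, $\int_{B_r}e\lesssim r^{1+\delta}$ in admissible charts when $\rho>1$. Extending $\mathfrak m_\alpha$ by $0$ to $t<0$, we define
$$a(t)^2=1+\sum_{r=1,\frac12,\frac14,\dots}r^{2\delta-1}\int_{t-r}^t\mathfrak m_\alpha .$$
By c), $a\in L^2(0,t_*)$.

**Proposition 1.3.2.** *If $\rho>1$ on $[t_0-1,t_0]$, then in the admissible charts of $\Sigma_{t_0}$,*
$$r^{-1}\int_{B_r}\big(e+|\partial n|^2\big)\lesssim\min\big(r^{4\delta},\,a(t_0)^2r^{1+2\delta}\big),\qquad r\le\tfrac12.\tag{1.7}$$

**Proof.** *A space-time chart.* Cut off the harmonic coordinates outside $B_{1/2}$ to obtain a function $x_0$ on $\Sigma_{t_0}$. Apply 1.3.1 with $L=1$ and $\mathsf y=x_0-\Delta x_0$, so that $x(t_0)=x_0$.

By the maximum principle and the elliptic estimates, the following hold uniformly on $[t_0-1,t_0]$. The functions $\langle dx^i,dx^j\rangle$, $n$, $b$ are bounded in $C^\delta$. The integrals of $|k|^2,|\nabla^2x|^2,|\nabla n|^2,|\nabla b|^2$ over balls of radius $r$ are $\lesssim r^{1+\delta}$.

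Going backwards in time, let the ball $|x|<1/2$ shrink with speed $\sup|b|$. As long as $\frac13\le g\le3$ on it, $x$ is a chart, being obtained from $x_0$ by the flow of $b$. There $g$ is $C^\delta$ in $x$, and $\partial_tg$ is bounded in $L^2$ by (1.4), so $g$ is Hölder in $t$. By continuity, $x$ is a chart on a cylinder $\mathcal C_c=[t_0-c,t_0]\times B_c$ of uniform size. Moreover $|V|\lesssim t_0-t$ there.

*Decay.* Let
$$\mathsf E(r)=\sup_{t_0-r\le t\le t_0}r^{-1}\int_{B_r}|u|^2,\qquad\mathsf K(r)=r^{-2}\iint_{\mathcal C_r}|k|^2 .$$
We claim that there are uniform constants $\theta,r_0,C$ such that
$$\mathsf E(\theta r)\le\theta^{3/2}\mathsf E(r)+C(\mathsf K(r)+r^2),\qquad r\le r_0.\tag{1.8}$$

Fix a small $\theta$ and suppose this fails. We get a sequence with $r_j\to0$, $\eta_j^2:=\mathsf E(r_j)\to0$ and $\mathsf K(r_j)+r_j^2=o(\eta_j^2)$. Rescale $\mathcal C_{r_j}$ to $\mathcal C_1$. Then $V$ and $L^2$ are $o(\eta_j^2)$. The oscillation of $g$ and the spatial oscillations of $n,b$ tend to $0$.

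Subtract from $g$ its mean on $\mathcal C_1$, subtract from $n,b$ their spatial means, and divide by $\eta_j$. By (1.4) the first quantity subconverges in $C_tL^2$ to some $\mathsf g$. The other two subconverge weakly to $\mathsf n,\mathsf b\in L^\infty_tH^1$, which are harmonic in $x$. The limits of (1.4) and (1.5) are
$$\partial_t\mathsf g+\bar b(t)\cdot\partial\mathsf g=-\mathcal L_{\mathsf b}\bar g,\qquad\bar n(t)\,\bar\Delta\mathsf g=-2\partial^2\mathsf n,$$
with $\bar b$ bounded and $\bar n\ge\Delta_1^{-1}$. So $\mathsf g$ is Lipschitz on $\mathcal C_{1/2}$, with a uniform constant.

We also compare $n$ and $b$ with the harmonic functions having the same boundary values. The differences have energy $o(\eta_j^2)$, because the oscillations tend to $0$. Taking now for $\bar g$ the mean on $\mathcal C_{4\theta}$, we obtain at each time of that cylinder
$$\int_{B_{4\theta}}\big(\theta^{-2}|g-\bar g|^2+|\partial n|^2+|\partial b|^2\big)\le(C\theta^3+o(1))\eta_j^2 .$$

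Test (1.5) with $\zeta(t)\chi^2(g-\bar g)$. Here $\chi$ is a cut-off for $B_{2\theta}$, and $\zeta$ is compactly supported in the time interval of $\mathcal C_{2\theta}$ and equals $1$ on it outside a set of length $\theta^4$. The terms containing $k$ or $V$, and the cubic terms, are $o(\eta_j^2)$. Hence
$$\iint_{\mathcal C_{2\theta}}|u|^2\le(C\theta^4+o(1))\eta_j^2 .$$
Lemma 1.3.1 turns this into $\mathsf E(\theta)\le(C\theta^2+o(1))\eta_j^2$, a contradiction for small $\theta$.

Finally, (1.2) and a) give $\mathsf K(r)\lesssim r^{\alpha}\int_{t_0-r}^{t_0}\mathfrak m_\alpha$, which is bounded by the right side of (1.7). Iterating (1.8) proves (1.7). ∎

By Morrey's lemma, (1.7) bounds $g$ in $C^{2\delta}$.

#### 1.3.3 Harmonic radius and global coordinates

**Proposition 1.3.3.** $\inf_{[0,t_*)}\rho>0$.

**Proof.** Otherwise choose $t_j$ with $\rho(t_j)\to0$ and $\rho\ge\rho(t_j)/2$ on $[0,t_j]$. Magnify so that $\rho(t_j)=4$, and take a base point with no admissible chart of radius $5$. By the $C^{2\delta}$ bound, the leaves $\Sigma_{t_j}$ subconverge in the pointed $C^\delta$ topology to a complete manifold $(N,g)$. By b), $N$ has Euclidean volume growth.

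After magnification $\int\mathfrak m_\alpha\,dt\to0$. On each cylinder $\mathcal C_c$ we therefore have $k\to0$ in $L^2$. By (1.3), $b\to0$ in $L^2_tL^\infty$ and $V\to0$ uniformly. So $g_j$ converges uniformly to the time-independent metric $g$.

At each time, $n_j$ is precompact in $C^0$ and $\Delta n_j$ is bounded in $L^1$, so $n_j$ is precompact in $H^1_{loc}$. Testing (1.5) with $\phi(t,x)(g_j-g)$, for a cut-off $\phi$, now shows that $\partial g_j\to\partial g$ in $L^2_{loc}$.

We may thus pass to the limit in (1.5). Let $\bar n$ be the limit of the time averages of $n_j$ along normal curves. Then, on $N$,
$$\bar n\,Ric=\nabla^2\bar n,\qquad\Delta\bar n=0,\qquad\Delta_1^{-1}\le\bar n\le1 .$$
Hölder continuous $H^1$ solutions of this system are smooth in harmonic coordinates. The complete metric $\bar n^2g$ has Ricci curvature $2(d\log\bar n)^2\ge0$, and $\log\bar n$ is a bounded harmonic function for it. By [Ya], $\bar n$ is constant.

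Hence $N$ is flat, and $N=\mathbb R^3$ by the volume growth. Solving a Dirichlet problem on a large ball then gives admissible charts of radius $5$ at the base points, a contradiction. ∎

We magnify once more, so that $\rho>1$. For $\nu\ge1$ we put
$$\varrho_\nu(t)=\nu^{-\delta}\min\big(1,\,a(t)\nu^{-1/2}\big).$$

**Proposition 1.3.4.** *For $\mathsf y=y$ and $L$ large, $x$ is a global chart in which $g$ is uniformly elliptic, $\gamma,V,\partial V$ are bounded, and*
$$r^{-1}\int_{B_r}|u|^2\lesssim\varrho_{1/r}^2\quad(r\le1),\qquad|\gamma(x)-\gamma(x-z)|\lesssim\varrho_\nu\langle\nu z\rangle.\tag{1.9}$$

**Proof.** By (1.7) and (1.3), the field $b$ of each cylinder $\mathcal C_c$ satisfies $\|b\|_{C^{1,\delta}}\lesssim a^2$. Its flow is therefore uniformly $C^{1,\delta}$, and so is the inverse flow. Composing boundedly many such flows, we see that $g$ is uniformly elliptic and uniformly $C^\delta$ in the coordinates $y$.

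We have $(\Delta-L^2)(x-y)=-\Delta y$. The Schauder estimates in divergence form, on balls of radius $1/L$, give $|\partial_y(x-y)|\lesssim L^{-\delta}$. So $x$ is a global chart for large $L$, and $V,\partial V$ are bounded.

Since $x\in W^{2,p}$ in harmonic charts, (1.7) holds in the chart $x$. By (1.3), the global field $b$ satisfies $\int_{B_r}|\Delta b|\lesssim r\varrho_{1/r}^2$ and $\operatorname{osc}_{B_r}b\lesssim\min(a^2r,r^{2\delta})$. Caccioppoli's inequality gives the bound for $\partial b$. The last inequality is Morrey's lemma. ∎

We use this chart from now on.

### 1.4 Reduction to half-wave equations

Let $P_\nu$, $\nu=1,2,4,\dots$, be Littlewood–Paley projections, and let $f_\nu=P_\nu f$. We write $f_{\ll\nu}=\sum_{\nu'\le\nu/K}f_{\nu'}$, where $K=2^{10}$.

A symbol depending smoothly on $\gamma$ is always expanded in a rapidly convergent series $q=\sum_jc_j(\gamma)q_j$. We set $q(x,D)=\sum c_j(\gamma)q_j(D)$, and define $q_\nu(x,D)$ and $q_{\ll\nu}(x,D)$ by projecting the coefficients.

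For $s$ large we define
$$\mathcal E(t)=\sup_\nu\nu^s\big(\|u_\nu\|_{2}+\nu\|V_\nu\|_{2}\big).$$
Thus $\|u_\nu\|_2\le\nu^{-s}\mathcal E$, and $\|u_\nu\|_\infty\lesssim\nu\varrho_\nu$ by (1.9). At frequency $\nu$ we write $f\equiv f'$ when the difference gains a factor $\varrho_\nu$ in both bounds:
$$\|f-f'\|_\infty\lesssim\nu\varrho_\nu^2,\qquad\|f-f'\|_2\lesssim\varrho_\nu\nu^{-s}\mathcal E .$$
Note that $\sum_\nu\nu\varrho_\nu^2\lesssim a^2$.

**Lemma 1.4.1.** *If $F$ is smooth and $m(D)$ is a smooth multiplier adapted to $|\xi|\sim\nu$, then*
$$m(D)(F(\gamma)u)\equiv F(\gamma)m(D)u,\qquad\nu^{-1}m(D)(F(\gamma)\,u\,u)\equiv0 .$$

**Proof.** The $L^\infty$ bounds follow by integrating the kernel against (1.9).

For the $L^2$ bounds, Moser's estimate gives $\|F(\gamma)_{\nu'}\|_2\lesssim\nu'^{-s-1}\mathcal E$ for $\nu'>1$. In the first relation, the frequencies $\ll\nu$ of $F(\gamma)$ give a commutator of norm $\lesssim\varrho_\nu$. The other frequencies contribute $\lesssim\sum_{\nu'\gtrsim\nu}\nu'^{-s-1}\mathcal E\cdot\nu'\varrho_{\nu'}$.

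It follows that $F(\gamma)u$ obeys the same dyadic bounds as $u$. The second relation then follows from the paraproduct decomposition. ∎

Apply the lemma to the elliptic equations for $n,b,\ell$. We get $\partial n_\nu\equiv\partial b_\nu\equiv\partial\ell_\nu\equiv0$, and hence
$$\|\partial n\|_\infty+\|\partial b\|_\infty\lesssim a^2.\tag{1.10}$$

Let $\Pi(g,\xi)$ be the $g$-orthogonal projection onto the symmetric tensors that are traceless and transverse to $\xi$. For $\sigma=\pm$ and $\nu\ge K$ we define
$$q^\sigma(G,G')=\Pi\big(G'+\tfrac{i\sigma}2|\xi|_gG\big),\qquad\psi^\sigma_\nu=q^\sigma_{\ll\nu}(x,D)(g_\nu,k_\nu).$$
By (1.2), (1.6) and the lemma, the parts of $k_\nu$ and $\nu g_\nu$ that are not transverse and traceless are $\equiv0$. Therefore
$$k_\nu\equiv\sum_\sigma\tfrac12\Pi(x,D)\psi^\sigma_\nu,\qquad\nu g_\nu\equiv\sum_\sigma\Big(\frac{\sigma\nu\Pi}{i|\xi|_g}\Big)(x,D)\psi^\sigma_\nu.\tag{1.11}$$
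With $\operatorname{Re}B=\frac12(B+B^*)$, we put
$$p^\sigma=\sigma n|\xi|_g+b\cdot\xi,\qquad H^\sigma=\sum_{\lambda\ge K}H_\lambda^\sigma,\qquad H_\lambda^\sigma=\operatorname{Re}\big(p^\sigma_{\ll\lambda}(x,D)P_\lambda\big).$$

**Definition.** Fix signs $\sigma_0,\sigma_1,\sigma_2$ and frequencies $\mu,\lambda\lesssim\lambda'$. Put $\kappa=1+\lambda'/\lambda$ and
$$\Phi=\sigma_2|\xi+\eta|_g-\sigma_1|\xi|_g-\sigma_0|\eta|_g .$$
This function vanishes exactly when $\sigma_0\eta$, $\sigma_1\xi$ and $\sigma_2(\xi+\eta)$ have the same direction. A *null form* is an operator
$$\mathcal N[h]v(x)=\mu\,n(x)\iint e^{ix\cdot(\eta+\xi)}m(g(x);\eta,\xi)\big(\hat h(\eta),\hat v(\xi)\big)\,d\eta\,d\xi,$$
whose symbol $m$ has the following properties:

- it is supported in $|\eta|\sim\mu$, $|\xi|\sim\lambda'$, $|\xi+\eta|\sim\lambda$;
- each of its derivatives in $(g,\eta/\mu,\xi/\lambda')$ is bounded by a power of $\kappa$;
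- it vanishes to second order on $\{\Phi=0\}$.

**Proposition 1.4.2.** *We have*
$$\|(\partial_t+ip^\sigma(x,D))\psi^\sigma_\nu\|_\infty\lesssim\nu^2\varrho_\nu^2,\tag{1.12}$$
$$(\partial_t+iH^{\sigma_2})\psi^{\sigma_2}_\lambda=\sum_{\sigma_0,\sigma_1}\ \sum_{\lambda'\gtrsim\lambda}\ \sum_{K\le\mu\le\lambda'}\mathcal N[\mu^{-1}\psi^{\sigma_0}_\mu]\psi^{\sigma_1}_{\lambda'}+O_{L^2}(a^2\lambda^{-s}\mathcal E),\tag{1.13}$$
*where the $\mathcal N$ are null forms with uniform bounds.*

**Proof.** Let $U=(g,k)$ and $A(G,G')=(-2nG',\frac n2|\xi|_g^2G)$. Then $q^\sigma A=-i\sigma n|\xi|_gq^\sigma$.

By Lemma 1.4.1, $\partial_0U_\nu-A(x,D)U_\nu$ has components of sizes $\nu\varrho_\nu^2$ and $\nu^2\varrho_\nu^2$ in $L^\infty$. By (1.4) and (1.9), the space and time derivatives of the coefficients of $q^\sigma_{\ll\nu}$ are $O(\nu\varrho_\nu)$. This gives (1.12).

*Freezing the coefficients.* For (1.13), split each bilinear term into a factor of frequency $\mu$, measured in $L^\infty$, and a factor of frequency $\lambda'\ge\mu$, measured in $L^2$. All such terms below have size $\mu\varrho_\mu\lambda'^{-s}\mathcal E$.

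Replacing a factor by an equivalent one, or moving a coefficient $F(\gamma)$ across a multiplier, gains a factor $\kappa^C\varrho_\mu$. For large $s$ the resulting terms sum to an error as in (1.13). So do the terms with $\mu<K$. We may therefore use (1.11) and compute symbols with frozen coefficients. Each symbol then contains the factors $\Pi(\eta)$ and $\Pi(\xi)$.

*The equation for $U_\lambda$.* By (1.10) and $\partial n_\nu\equiv\partial b_\nu\equiv0$, the commutators with $n$ and $b$ are errors. So are the last three terms of (1.5). Modulo errors,
$$\partial_0U_\lambda=A_{\ll\lambda}(x,D)U_\lambda-\big(2\partial_{(i}[(g_{j)l})_{\ll\lambda}b^l_\lambda],\ \partial_i\partial_jn_\lambda\big)+(0,\,T_1+T_2),$$
$$T_1=P_\lambda(n\mathcal Q),\qquad T_2=\tfrac12(ng^{lm})_{\ll\lambda}\partial_l\partial_mg_\lambda-\tfrac12P_\lambda(ng^{lm}\partial_l\partial_mg).$$

We apply $q_{\ll\lambda}(x,D)$, where $q=q^{\sigma_2}$. It annihilates the second term, since $\Pi$ kills symmetrized gradients. We also use $c_{\ll\lambda}c'_{\ll\lambda}-(cc')_{\ll\lambda}=O(\varrho_\lambda^2)$ for coefficients $c,c'$. Three kinds of bilinear terms remain. Each is $n$ times a symbol whose only coefficient is $g$.

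(i) Consider $T_2$, the composition error of $q$ with $A$, and the difference between $H^{\sigma_2}$ and $p^{\sigma_2}_{\ll\lambda}(x,D)$. They come from variations of the quadratic form $g^{-1}$. In each, a tensor transverse to one frequency is evaluated twice on another frequency. This vanishes to second order when the frequencies are collinear.

(ii) Consider the time derivative of the coefficients of $q$, together with the composition error of $p^{\sigma_2}$ with $q$. Here $\mu\le\lambda/K$. By (1.11) their sum has the symbol
$$in\big(\sigma_2|\xi+\eta|_g-\sigma_2|\xi|_g-\sigma_0|\eta|_g\big)\,\partial_gq(\xi)\cdot\hat g_\mu(\eta).$$
If $\sigma_1=\sigma_2$ the bracket is $\Phi$, which vanishes to second order on its zero set. Otherwise $\Phi$ has no zero on the support.

(iii) Paired with a third tensor, $T_1$ gives scalar cut-offs times a rotation-invariant trilinear form $\mathcal T(\eta,\xi)$, with a projection $\Pi$ in all three arguments.

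Suppose that $\eta$ and $\xi$ lie on one axis, and let $W$ be the space of traceless tensors transverse to it. The rotation $O$ by $\pi/2$ about this axis acts on $W$ as $-1$. Hence $\mathcal T(\eta+O\zeta,\xi)=-\mathcal T(\eta+\zeta,\xi)$ on $W^3$, for $\zeta$ orthogonal to the axis. So this restriction vanishes at $\zeta=0$ and is even in $\zeta$, and it is therefore $O(|\zeta|^2)$. For small $\zeta$ the three projections map $W$ isomorphically onto their ranges, so the whole form is $O(|\zeta|^2)$. ∎

### 1.5 The null form estimate

On compact time intervals $H^\sigma$ is a symmetric pseudodifferential operator of order one with smooth coefficients. Let $S_\sigma(t)$ be its unitary propagator, $\partial_tS_\sigma=-iH^\sigma S_\sigma$.

For an operator $B(t)$ with input sign $\sigma_1$ and output sign $\sigma_2$ we set
$$B^\sharp=S_{\sigma_2}^*BS_{\sigma_1},\qquad\mathcal DB=\partial_tB+i(H^{\sigma_2}B-BH^{\sigma_1}).$$
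Then $\partial_tB^\sharp=(\mathcal DB)^\sharp$, and $\mathcal D$ obeys Leibniz's rule. Norms without a subscript are $L^2$ operator norms.

We measure time by $w(I)=\int_Ia^2dt$, and define
$$|F|_{\tau,J}=\sup_{I\subset J}\Big(\frac{w(J)}{w(I)}\Big)^{\tau}\Big\|\int_IF^\sharp dt\Big\|,\qquad\|B\|_{\tau,J}=\sup_J\|B\|+|\mathcal DB|_{\tau,J}.$$
These quantities increase with $\tau$. A function is treated as an operator from $\mathbb C$ to $L^2$. The Young–Loève inequality [Yo] states that
$$|BFB'|_{\tau,J}\lesssim\|B\|_{\tau',J}\,|F|_{\tau,J}\,\|B'\|_{\tau',J}\qquad\text{if }\tau+\tau'>1.\tag{1.14}$$

**Theorem 1.5.1.** *There are $w_0>0$ and $C_0$, independent of $s$, such that for every null form and every compact interval $I\subset[0,t_*)$ with $w(I)\le w_0$,*
$$\big|\mathcal N[\mu^{-1}\psi_\mu^{\sigma_0}]\big|_{\beta,I}\lesssim\kappa^{C_0}\mu^{-\epsilon}w(I)^\beta .$$

This is proved in Section 2.

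### 1.6 Closure of the estimates

Take $s>C_0$ large and $I=[t_1,t_2]\subset[0,t_*)$. Let
$$X=\sup_{\lambda,\sigma}\lambda^s\|\psi^\sigma_\lambda\|_{\beta,I},\qquad\mathcal E^*=\sup_I\mathcal E .$$
Both are finite, since the solution is regular. By (1.13), (1.14) and Theorem 1.5.1,
$$X\lesssim\mathcal E(t_1)+w(I)^\beta X+w(I)\,\mathcal E^*.\tag{1.15}$$

We now recover $\mathcal E^*$ from $X$. Fix a large frequency $\nu_0$.

- For $\nu>\nu_0$, (1.11) and $\partial n_\nu\equiv\partial b_\nu\equiv0$ give $\nu^s\|u_\nu\|_2\lesssim X+\nu_0^{-\delta}\mathcal E^*$.
- For $\nu\le\nu_0$, (1.4), (1.5) and (1.9) give $\|\partial_t(k_\nu,\partial g_\nu)\|_2\le C_{\nu_0}\mathcal E$.
- The low frequencies of $\partial n$ and $b$ are controlled by $\|\nabla n\|_2+\|b\|_{H^1}\lesssim\|k\|_2$. This follows by testing their equations with $1-n$ and $b$.
- The transport equation $\partial_0V=L^2b$, together with (1.10) and the bound on $\partial V$, gives $\partial_t\|V_\nu\|_2\lesssim a^2\nu^{-s-1}\mathcal E$.

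Altogether,
$$\mathcal E^*\le CX+C\nu_0^{-\delta}\mathcal E^*+C_{\nu_0}\big(\mathcal E(t_1)+w(I)\mathcal E^*\big).\tag{1.16}$$
Choose $\nu_0$ large, and then $t_1$ so close to $t_*$ that $w([t_1,t_*))$ is small. Then (1.15) and (1.16) give $\mathcal E^*\lesssim\mathcal E(t_1)$, uniformly in $t_2$.

### 1.7 Conclusion

Since $s$ is arbitrary, $u$ is bounded in every Sobolev space up to $t_*$. By the Gauss and Codazzi equations, so is the space-time curvature. In particular $k$ and $\nabla\log n$ are bounded, and Theorem 1.1.1 provides the extension. This proves Theorem 1.1.2. ∎

## 2. Null forms on a Hölder background

### 2.1 Definitions

In this section the implicit constants may contain powers of $\kappa$ depending only on $\epsilon$. With this convention $\lambda\sim\lambda'$. We write $\tau_zf(x)=f(x-z)$.

A Fourier multiplier supported in $|\xi|\sim\lambda$ has *aperture* $\vartheta$ if its kernel $\mathcal K$ satisfies
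$$\int|\mathcal K(z)|\langle\lambda\vartheta z\rangle^Ndz\lesssim_N1\qquad\text{for all }N.$$
A smooth cut-off to a sector of angle at least $\vartheta$ is an example.

We will use two elementary facts. First, $\|[H^\sigma,f]\|\lesssim\nu\|f\|_\infty$ when $f$ has frequencies $\lesssim\nu$. Second, $\int_Ia\,dt\le w(I)$, and
$$\min(\nu^{1/2}w,\,w^{1/2})\le\nu^\epsilon w^\beta.\tag{2.1}$$

**Lemma 2.1.1.** *Suppose that $\mathcal DB=N+G$ on $J$, with $\|B\|\lesssim\theta ad^{-1/2}$ and $\|N\|\lesssim\theta ad^{1/2}$ for some constants $\theta,d>0$. Then*
$$|N|_{1/2,J}+|\mathcal DB|_{1/2,J}\lesssim\theta w(J)^{1/2}+|G|_{1/2,J}.$$
*If $|J|\ge1/d$, the same bound holds for $\sup_J\|B\|$.*

**Proof.** Let $I\subset J$. If $|I|\le2/d$, Cauchy–Schwarz gives $\int_I\|N\|\lesssim\theta w(I)^{1/2}$.

Otherwise there are times within $1/d$ of each end of $I$ at which $a^2\le d\,w(I)$, so that $\|B\|\lesssim\theta w(I)^{1/2}$. Integrate the equation between these two times, and apply the first case to the remaining pieces.

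If $|J|\ge1/d$, then $J$ itself contains such a time, which gives the last claim. ∎

**Lemma 2.1.2.** *For smooth $c$, multiplication by $c(g)$, with equal input and output signs, satisfies $\|c(g)\|_{\beta,J}\lesssim1$ when $w(J)\le1$.*

**Proof.** By (1.4) and (1.9), $\|c(g)_\nu\|\lesssim a\nu^{-1/2-\delta}$ and $\|\mathcal Dc(g)_\nu\|\lesssim a\nu^{1/2-\delta}$. Apply Lemma 2.1.1 with $d=\nu$, then (2.1), and sum over $\nu$. ∎

### 2.2 Strategy of the proof

We first describe the argument informally. Waves meeting at an angle $\vartheta$ interact with strength $\mu\vartheta^2$, and the interaction oscillates at the same rate $\mu\vartheta^2$. So the normal form has a bounded symbol, but its angular derivative has size $1/\vartheta$. Since the background deflects the waves, a direct estimate of the errors loses this factor.

The direction of a wave will however turn out to be Hölder continuous in the time $w$, with exponent $\beta>1/2$. On an interval with $w\ll\vartheta^2$ the sectors are thus almost preserved, and the errors are Young integrals. There are about $\vartheta^{-2}$ such intervals, and each contributes about $\vartheta^2$. The regularity of the direction is itself a null form estimate, so we argue by bootstrap.

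### 2.3 Bootstrap assumption and consequences

For $\nu\le\lambda/K$ and $z\in\mathbb R^3$ let
$$F_{\lambda,\nu,z}=\lambda^{-1}(p^\sigma_\nu-\tau_zp^\sigma_\nu)(x,D)P_\lambda ,$$
with input and output sign $\sigma$. We fix a compact interval $I$ with $w(I)\le w_0\le1$. We assume that, for all parameters and all $J\subset I$,
$$\Big\|\int_JF^\sharp_{\lambda,\nu,z}\,dt\Big\|\le w_0^{-\epsilon}\nu^{-\epsilon}\big(\min(|z|,\nu^{-1})+|z|w(J)^{1/2}\big)w(J)^\beta.\tag{B}$$
Note that $w_0^{-\epsilon}w(J)^\beta\le w(J)^{1/2}$. The constants below do not depend on $w_0$.

**Lemma 2.3.1.** *Let $M$ have aperture $\vartheta$ at frequency $\lambda$, with equal input and output signs. Then for $J\subset I$,*
$$|\mathcal DM|_{\beta,J}\lesssim\vartheta^{-1}w(J)^{1/2},\qquad\|[M,c(\gamma)]\|\lesssim a(\lambda\vartheta)^{-1/2}.\tag{2.2}$$
*Given finitely overlapping sectors $\Omega_\omega$ of angle $\sim\vartheta$ in $|\xi|\sim\lambda$, there are multipliers $M_\omega$, equal to $1$ on $\Omega_\omega$, such that $\mathbf M=(M_\omega):L^2\to\ell^2L^2$ is bounded and satisfies (2.2).*

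**Proof.** Let $\mathsf t=w_0^{-\epsilon}\langle\lambda z\rangle w(J)^\beta$. Let $Y$ be the least constant such that the increment of $(\tau_zP_\lambda)^\sharp$ over $J$ is at most $Y\mathsf t$, for all $\lambda,z,J$. It is finite by regularity.

We have
$$[H_{\lambda''},\tau_{z'}]=\lambda''\sum_\nu\operatorname{Re}F_{\lambda'',\nu,z'}\,\tau_{z'} .$$
Write $\tau_zP_\lambda$ as an average of translations $\tau_{z'}$. Only $\lambda''\sim\lambda$ contributes to its commutator with $H$, and we may insert $\sum_{\lambda'''\sim\lambda}P_{\lambda'''}$ next to $\tau_{z'}$. By (B) and (1.14), the increment is at most $C\mathsf t(1+Y\mathsf t)$.

The increment is also at most $2$. Using the first bound for $\mathsf t\le1/(2C)$ and the second otherwise, we get $Y\lesssim1$.

Integrating against the kernel of $M$ gives the first estimate in (2.2). The second follows from $\|[\tau_z,c(\gamma)]\|\lesssim a|z|^{1/2}$.

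For the last claim, take $\varphi\in C_c^\infty$ with $\sum_{j\in\mathbb Z^3}\varphi^2(\xi-j)=1$. Let $\tilde P$ be an annular cut-off equal to $1$ on all the sectors, and let $T_j=\varphi(D/(\lambda\vartheta)-j)\tilde P$. Poisson's formula gives
$$\sum_je^{ij\cdot\zeta}\varphi(\xi-j)=\sum_{l\in\mathbb Z^3}\hat\varphi(\zeta+2\pi l)\,e^{i(\zeta+2\pi l)\cdot\xi}.$$
So $\sum_je^{ij\cdot\zeta}T_j$ is $\tilde P$ times a rapidly convergent sum of translations at scale $1/(\lambda\vartheta)$, and it satisfies (2.2) uniformly in $\zeta$. By Plancherel's theorem in $\zeta$, so does $\mathbf T=(T_j)$. We take $M_\omega=\mathbf T^*1_\omega\mathbf T$, where $1_\omega$ retains the $j$ such that the support of $T_j$ meets $\Omega_\omega$. ∎

The primary estimate is the following.

**Proposition 2.3.2.** *Assume (B). Let $h$ have frequency $\sim\mu$ and satisfy, for some $\Lambda\ge1$,*
$$\|h\|_\infty\le a\mu^{-1/2},\qquad\|(\partial_t+ip^{\sigma_0}(x,D))h\|_\infty\le\Lambda a^2 .$$
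*Then every null form satisfies*
$$\Big\|\int_I\mathcal N[h]^\sharp dt\Big\|\lesssim\mu^{2\epsilon}\big(w(I)^{1/2}+\Lambda w(I)\big).$$

By subdividing $I$ we may assume $\Lambda w(I)^{1/2}\le1$. We may also assume that $\mu$ and $\lambda$ are large, since otherwise the bound $\|\mathcal N[h]\|\lesssim a\mu^{1/2}$ suffices.

### 2.4 Error terms

In this subsection we suppose that $\sigma_1=\sigma_2$ or $\mu\sim\lambda$. Let $\Theta$ be the largest angle between $\sigma_0\eta$, $\sigma_1\xi$ and $\sigma_2(\xi+\eta)$. With lengths and angles measured by $g$,
$$|\xi+\eta|^2-(\sigma_0|\eta|+\sigma_1|\xi|)^2=-2\sigma_0\sigma_1|\eta||\xi|\big(1-\cos\angle(\sigma_0\eta,\sigma_1\xi)\big).$$
This gives the classical relation
$$|\Phi|\sim\mu\Theta^2.\tag{2.3}$$

When the three directions are within $O(\theta)$ of a unit vector $\omega$, we use *normalized variables*. These rescale $\eta$ by $(\mu,\mu\theta,\mu\theta)$ and $\xi$ by $(\lambda',\lambda'\theta,\lambda'\theta)$, the first axis being $\omega$. By Taylor's formula, $m/\theta^2$ and $\Phi/(\mu\theta^2)$ have bounded derivatives in $g$ and in these variables.

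Fix $\vartheta\in[\mu^{-1/4},1]$ and an interval $J\subset I$ such that, with $w=w(J)$,
$$\Lambda w^{1/2}\le\mu^{-\epsilon}\vartheta,\qquad|J|\ge(\mu\vartheta^2)^{-1}.\tag{2.4}$$
We omit $J$ from the norms. By Lemma 2.3.1, multipliers of aperture $\vartheta$ satisfy $|\mathcal DM|_\beta\lesssim\mu^{-\epsilon}$.

For $\vartheta\le\theta\lesssim1$, a *block of angle $\theta$* is an operator
$$Z=M_2\,f\,M_1,\qquad f=M_0h .$$
Here $M_0,M_1,M_2$ have aperture $\vartheta$ at the frequencies $\mu,\lambda',\lambda$, and $M_i$ is supported within an angle $O(\theta)$ of $\sigma_i\omega$.

Let $N_Z$ be the operator whose symbol is that of $Z$ multiplied by $n\Phi$, with the coefficients on the left. Expanding $\Phi$ in a Fourier series in the normalized variables gives $\|N_Z\|\lesssim\theta^2a\mu^{1/2}$.

**Lemma 2.4.1.** *Every block of angle $\theta$ satisfies*
$$\|Z\|_{1/2}+|\mathcal DZ-iN_Z|_\beta\lesssim\theta w^{1/2}.$$

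**Proof.** Let $\mathcal P(Y)$ be the statement that $\|Z\|_{1/2}\lesssim Y\theta w^{1/2}$ for all blocks of all angles. The constant may depend on the support conditions and on finitely many moments of the kernels. It is linear in the moments of $M_0$.

*Step 1: the initial bound.* If $\sigma_1=\sigma_2$, then $\|\mathcal Df\|\lesssim a\mu^{1/2}+\Lambda a^2$. If $\mu\sim\lambda$, the same bound holds for $\mathcal DZ$. Lemma 2.1.1 with $d=\mu$, together with Lemma 2.3.1, gives $\|Z\|_{1/2}\lesssim w^{1/2}$. So $\mathcal P(\mu^{1/4})$ holds.

We now assume $\mathcal P(Y)$ and prove
$$|\mathcal DZ-iN_Z|_\beta\lesssim(1+\mu^{-\epsilon}Y)\,\theta w^{1/2}.\tag{2.5}$$
Call an operator *harmless* if its norm is $\lesssim\Lambda a^2\theta/\vartheta$. By (2.4), a harmless operator contributes $O(\theta w^{1/2})$ to (2.5).

*Step 2: the outer multipliers.* The operator $H^\sigma$ changes a frequency by a small fraction of its length. So $\mathcal DM_2=(\mathcal DM_2)M_2'$, where $M_2'$ is a smooth cut-off at scale $\lambda$ around the support of $M_2$.

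If $\theta$ is small, the output of $fM_1$ lies within $O(\lambda\theta)$ of the line $\mathbb R\omega$. We may then cut $M_2'$ down to an angle $O(\theta)$. In all cases $M_2'fM_1$ is a block of angle $\theta$, and (1.14) gives
$$|(\mathcal DM_2)fM_1|_\beta\lesssim\mu^{-\epsilon}Y\theta w^{1/2}.$$
The term $M_2f\,\mathcal DM_1$ is treated in the same way.

*Step 3: the principal term.* Near frequency $\lambda$, $H^\sigma$ is a sum of terms $\frac12(cq+qc)$. Here $q$ is a multiplier of order one, and $c$ is a coefficient truncated at a frequency $\sim\lambda/K$. We have
$$[\tfrac12(cq+qc),f]=c[q,f]+\tfrac12[[q,f],c].$$
The double commutator has norm $\lesssim\lambda^{-1}\|\partial f\|_\infty\|\partial c\|_\infty\lesssim a^2$. Removing the truncation of $c$ costs $a\lambda^{-1/2}\|\partial f\|_\infty\lesssim a^2$.

If $\sigma_1\ne\sigma_2$, then $\mu\sim\lambda$, and we simply replace each $H^\sigma$ by $p^\sigma(x,D)$. This costs $a\lambda^{1/2}\|f\|_\infty\lesssim a^2$.

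The equation for $h$ gives
$$\partial_tf=-ip^{\sigma_0}(x,D)f+i\mathsf r+O(\Lambda a^2),\qquad\mathsf r=[p^{\sigma_0}(x,D),M_0]h .$$
Moreover $p^{\sigma_2}(\xi+\eta)-p^{\sigma_1}(\xi)-p^{\sigma_0}(\eta)=n\Phi$.

It remains to move the coefficients of $n\Phi$ to the left of $M_2$. We write $M_2=M_2M_2'$ and first commute them with $M_2'$, at a cost $O(a^2)$. The symbol is then $O(\mu\theta^2)$. By (2.2), commuting with $M_2$ costs $a(\lambda\vartheta)^{-1/2}\theta^2a\mu^{1/2}$, which is harmless. Thus
$$M_2(\mathcal Df)M_1=iN_Z+iM_2\,\mathsf r\,M_1+\text{harmless}.$$

*Step 4: the commutator.* Write $p^\sigma=\sum_jc_j(\gamma)q_j^\sigma(\xi)$, with $q_j^\sigma$ homogeneous of degree one and $q^-_j(\xi)=-q^+_j(-\xi)$. If $\mathcal K$ is the kernel of $M_0$, then
$$\mathsf r=\sum_\nu\mathsf r_\nu,\qquad\mathsf r_\nu=\sum_j\int\mathcal K(z)\,(c_{j,\nu}-\tau_zc_{j,\nu})\,\tau_zq_j^{\sigma_0}(D)h\,dz .$$
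The terms with $\nu\gtrsim\min(\mu,\lambda)$ sum to $O(a^2)$.

For smaller $\nu$, put $\theta_\nu=\theta+\nu/\mu$. By Fourier support, $\mathsf r_\nu$ is unchanged if we replace $h$ by $M_0'h$, where $M_0'$ is a smooth cut-off to a sector of angle $O(\theta_\nu)$. Terms with an additional factor $\theta_\nu$ are harmless, because
$$\sum_{\nu\lesssim\mu}\min\Big(1,\frac\nu{\mu\vartheta}\Big)a\nu^{-1/2}\cdot\theta_\nu\,a\mu^{1/2}\lesssim a^2(\theta\vartheta^{-1/2}+1).\tag{2.6}$$
In particular we may assume that $\theta_\nu$ is small.

When $\sigma\xi$ is within $O(\theta_\nu)$ of $\omega$,
$$q_j^\sigma(\xi)=(\omega\cdot\xi)\,q_j^+(\omega)+O(\theta_\nu|\xi|).$$
We use this on the support of $M_0'$, and then in the reverse direction on the support of $M_2$. This transfers $q_j$ from $h$ to the output. By (2.6), and up to harmless terms, $M_2\mathsf r_\nu M_1$ equals
$$\mu\sum_{\lambda''\sim\lambda}\int\mathcal K(z)\ \frac{\lambda''M_2}{\omega\cdot D}\ F^*_{\lambda'',\nu,z}\ Z_z\,dz,\qquad Z_z=M_2''\Big(\frac{\omega\cdot D}{\mu}\tau_zM_0'h\Big)M_1 .$$
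Here $M_2''$ is a cut-off of angle $O(\theta_\nu)$. It can be inserted because $F^*_{\lambda'',\nu,z}$ shifts frequencies by $O(\nu)$.

The operator $Z_z$ is a block of angle $\theta_\nu$, whose kernel moments are polynomial in $\mu\vartheta|z|$. Hence $\mathcal P(Y)$ gives
$$\|Z_z\|_{1/2}\lesssim\langle\mu\vartheta z\rangle^NY\theta_\nu w^{1/2}.$$
By (B) and (2.4),
$$\mu\,|F_{\lambda'',\nu,z}|_\beta\lesssim\nu^{-\epsilon}\langle\mu\vartheta z\rangle\min(\vartheta^{-1},\mu/\nu)\,w^{1/2}.$$
We have $\theta_\nu\min(\vartheta^{-1},\mu/\nu)\lesssim\theta/\vartheta$. Apply (1.14), integrate in $z$ and sum over $\nu$. The total is
$$\lesssim Y(\theta/\vartheta)\,w\le\mu^{-\epsilon}Y\theta w^{1/2}.$$
This proves (2.5).

*Step 5: iteration.* By (2.5) and Lemma 2.1.1 with $d=\mu\theta^2$, $\mathcal P(Y)$ implies $\mathcal P(1+\mu^{-\epsilon}Y)$. After $O(1/\epsilon)$ iterations we reach $\mathcal P(1)$. A last application of (2.5) completes the proof. ∎

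### 2.5 Proof of the primary estimate

*Opposite signs.* Suppose first that $\sigma_1\ne\sigma_2$ and $\mu\ll\lambda$, so that $|\Phi|\sim\lambda$. Let $B$ be the operator with symbol $\mu m/\Phi$ applied to $h$, with coefficients truncated at frequency $\lambda/K$. Then $\|B\|\lesssim a\lambda^{-1/2}$.

The coefficients of $B$ depend only on $g$, so their first derivatives in space and time are $O(a\lambda^{1/2})$. The same bound holds for the spatial derivatives of the coefficients of $H^\sigma$ at this frequency. Hence $\mathcal DB=i\mathcal N[h]+O(\Lambda a^2)$. Lemma 2.1.1 with $d=\lambda$ gives the result.

*Angular decomposition.* In the remaining cases, split $m$ smoothly according to $\Theta\sim\vartheta$, and then into sectors with centres $\omega$. By the null condition and the orthogonality of the sectors, the corresponding operator satisfies
$$\|\mathcal N_\vartheta\|\lesssim\vartheta^2a\mu^{1/2}.\tag{2.7}$$
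For the same reason the part $\Theta\lesssim\mu^{-1/4}$ has norm $\lesssim a$, and may be discarded.

For each of the $O(\log\mu)$ remaining values of $\vartheta$, cut $I$ into $\mathsf N=\lceil\mu^{2\epsilon}\vartheta^{-2}\rceil$ intervals $J$ with equal $w(J)$. We claim that
$$\Big\|\int_J\mathcal N_\vartheta^\sharp\,dt\Big\|\lesssim\vartheta\,w(J)^{1/2}.\tag{2.8}$$
Summing over $J$ then gives $\vartheta\mathsf N^{1/2}w(I)^{1/2}\lesssim\mu^\epsilon w(I)^{1/2}$, and summing over $\vartheta$ proves the proposition.

*Proof of (2.8).* If $|J|\le(\mu\vartheta^2)^{-1}$, it follows from (2.7) and Cauchy–Schwarz. Otherwise (2.4) holds.

By (2.3), each sector piece of $\mu m/\Phi$ has bounded derivatives in $g$ and in the normalized variables. Expanding in Fourier series, we write $\mathcal N_\vartheta$ as a rapidly convergent sum of operators
$$c(g)\sum_\omega N_{Z_\omega},$$
where the $Z_\omega$ are blocks of angle $\vartheta$. With the operators of Lemma 2.3.1,
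$$B:=\sum_\omega Z_\omega=\mathbf M_2^*\operatorname{diag}(Z_\omega)\,\mathbf M_1 .$$

We apply Leibniz's rule, Lemmas 2.3.1 and 2.4.1, and (1.14). By (2.2), moving the coefficients of the $N_{Z_\omega}$ to the left of $\mathbf M_2^*$ costs $O(a^2)$. We obtain
$$\mathcal DB=i\sum_\omega N_{Z_\omega}+G,\qquad|G|_{\beta,J}\lesssim\vartheta\,w(J)^{1/2}.$$
Lemma 2.1.1 with $d=\mu\vartheta^2$ gives $|\sum_\omega N_{Z_\omega}|_{1/2,J}\lesssim\vartheta w(J)^{1/2}$. By Lemma 2.1.2 and (1.14), multiplication by $c(g)$ preserves this bound. This proves (2.8), and with it Proposition 2.3.2. ∎

### 2.6 Closure of the bootstrap

Let $\nu\ge K$ and $\varsigma=\min(1,\nu|z|)$. On functions of frequency $\sim\nu$, the operator $1-\tau_z$ is a convolution whose kernel satisfies
$$\int|\mathcal K|\lesssim\varsigma,\qquad\int|\mathcal K(z')|\langle\nu z'\rangle\,dz'\lesssim\nu|z|.\tag{2.9}$$
Let $h^{\sigma_0}=(1-\tau_z)\nu^{-1}\psi_\nu^{\sigma_0}$. By (1.9), (1.12) and (2.9), the function $\varsigma^{-1}\nu^\delta h^{\sigma_0}$ satisfies the hypotheses of Proposition 2.3.2, up to a constant factor, with $\mu=\nu$ and $\Lambda=\nu|z|/\varsigma$.

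By Lemma 1.4.1, with indices raised by $g$,
$$p_\nu^\sigma=-\frac{\sigma n}{2|\xi|_g}(g_\nu)_{ij}\xi^i\xi^j+O(\varrho_\nu^2|\xi|).$$
After we insert (1.11), the main term is a null symbol of the type (i) in Proposition 1.4.2. Using (2.9) again,
$$F_{\lambda,\nu,z}=\nu^{-1}\sum_{\sigma_0}\mathcal N[h^{\sigma_0}]+O(|z|a^2\nu^{-2\delta}).$$
Proposition 2.3.2 now gives
$$\Big\|\int_IF^\sharp_{\lambda,\nu,z}\,dt\Big\|\lesssim\nu^{2\epsilon-\delta}\big(\min(|z|,\nu^{-1})+|z|w(I)^{1/2}\big)w(I)^{1/2}.$$

We also have the trivial bound $\|F_{\lambda,\nu,z}\|\lesssim\varsigma a\nu^{-1/2-\delta}$, which suffices by itself when $\nu<K$. Combining the two bounds by (2.1), and using $\delta=4\epsilon$, we recover (B) with $w_0^{-\epsilon}$ replaced by a constant $C$ independent of $w_0$. We fix $w_0$ such that $2C\le w_0^{-\epsilon}$.

On any compact subinterval of $[0,t_*)$, regularity gives (B) on all intervals with $w$ sufficiently small. If (B) holds on all intervals with $w\le w_1$, then it holds on them with half the constant. By bisection it then holds on all intervals with $w\le\min(2w_1,w_0)$. So (B) holds whenever $w(I)\le w_0$.

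Finally, by (1.12), Proposition 2.3.2 applies to a constant multiple of $h=\mu^{\delta-1}\psi_\mu^{\sigma_0}$, with $\Lambda=1$. Together with the trivial bound and (2.1), it gives
$$\Big\|\int_I\mathcal N[\mu^{-1}\psi^{\sigma_0}_\mu]^\sharp dt\Big\|\lesssim\kappa^{C_0}\mu^{3\epsilon-\delta}w(I)^\beta$$
for every interval with $w(I)\le w_0$. This is Theorem 1.5.1. ∎
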